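\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Quasi-cocycles, random walks, and rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated non-amenable group $G$ with an unbounded quasi-cocycle into $\ell^1(G)$ contains Morse free subgroups, and that random subgroups are of this kind. No action on a hyperbolic space is assumed. It follows that quasi-cocycles into $\ell^1(G)$ detect exactly the CAT(0) groups of rank one. The same method produces Morse free subgroups in every group which is integrably measure equivalent to an acylindrically hyperbolic group.
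\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Stallings \cite{St}, a finitely generated group $G$ splits over a finite subgroup if and only if $H^1(G,\Z G)\neq 0$. Thus a cohomological condition forces a strong form of negative curvature. Weaker forms of negative curvature produce \emph{quasi-cocycles}, that is, maps $q\colon G\to\ell^p(G)$ with
$$\sup_{g,h\in G}\|q(gh)-q(g)-gq(h)\|<\infty .$$
A quasi-cocycle which is not at bounded distance from a cocycle defines a non-zero class in $H^2_b(G,\ell^p(G))$. Non-zero classes exist for non-elementary hyperbolic groups \cite{MMS}, and more generally for acylindrically hyperbolic groups \cite{Ha,HO,BBF}. They underlie the rigidity theory of Monod and Shalom \cite{MSh}; see also \cite{Th}.

These constructions go from geometry to cohomology. Monod \cite{Mo} raised the problem of going back, and saying what such classes mean geometrically. For $p=2$ an unbounded quasi-cocycle says little about individual elements: Osin \cite{Os1} built finitely generated non-amenable torsion groups with unbounded cocycles into $\ell^2(G)$. In this paper we show that the case $p=1$ is different.

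A subgroup $H<G$ is \emph{Morse}, or strongly quasi-convex, if quasi-geodesics with endpoints in $H$ stay uniformly close to $H$. A probability measure $\mu$ on $G$ is \emph{admissible} if it is symmetric and its support is a finite generating set. We write $w_n^{(1)},\dots,w_n^{(k)}$ for the positions at time $n$ of $k$ independent $\mu$-random walks.

\begin{theorem}\label{T:main}
Let $G$ be a finitely generated non-amenable group which admits an unbounded quasi-cocycle into $\ell^1(G)$. Then, for every admissible $\mu$ and every $k\ge1$, the probability that $w_n^{(1)},\dots,w_n^{(k)}$ freely generate a Morse subgroup of $G$ tends to $1$ as $n\to\infty$.
\end{theorem}

In particular, all asymptotic cones of $G$ have cut points \cite{DMS}, and $G$ has the property $\mathrm{PP}(2)$ of Osin, Toyosawa and Yang \cite{OTY}. Non-amenability cannot be dropped: on $\Z^2$, the function $f(x)=(1+|x|)^{-3/2}$ gives an unbounded cocycle $g\mapsto gf-f$ into $\ell^1(\Z^2)$. For acylindrically hyperbolic groups, Morse free subgroups are known from \cite{DGO,Si1}, and random subgroups were studied by Taylor--Tiozzo \cite{TT} and Maher--Sisto \cite{MS}. Those arguments start from an action on a hyperbolic space, which is not available here.

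The full analogue of Stallings' theorem would say that $G$ is acylindrically hyperbolic. \emph{We do not prove this in general.} It does not follow formally from Theorem \ref{T:main}, because Abbott and Zbinden \cite{AZ} constructed a group with Morse elements and no loxodromic element for any action on a hyperbolic space. We do obtain it for two large classes of groups.

\subsection{Rank one}

An axial isometry of a CAT(0) space has \emph{rank one} if its axis bounds no flat half-plane. Bounded cohomology has been used to detect rank one for non-positively curved manifolds by Bestvina--Fujiwara \cite{BF}, for buildings by Caprace--Fujiwara \cite{CF}, and for cube complexes by Caprace--Sageev \cite{CS}. In each case, the step from cohomology to geometry uses a rank rigidity theorem for the spaces in question. The next result needs no such theorem.

\begin{theorem}[Detecting rank one]\label{T:rank}
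Let $G$ be a group which is not virtually cyclic, and which either acts properly and cocompactly on a proper CAT(0) space, or is a hierarchically hyperbolic group. The following are equivalent:
\begin{enumerate}
\item $G$ is acylindrically hyperbolic;
\item the comparison map $H^2_b(G,\ell^1(G))\to H^2(G,\ell^1(G))$ is not injective;
\item $G$ is non-amenable and has an unbounded quasi-cocycle into $\ell^1(G)$.
\end{enumerate}
In the CAT(0) case, these conditions hold if and only if $G$ contains a rank one isometry.
\end{theorem}

\subsection{Integrable measure equivalence}

Dahmani, Guirardel and Osin \cite[Section 9]{DGO} asked whether measure equivalence preserves acylindrical hyperbolicity. Under an integrability assumption in one direction, recalled in Section \ref{S:ME}, we show that the Morse subgroups survive.

\begin{theorem}[Measure equivalence]\label{T:ME}
Let $G$ and $H$ be finitely generated groups, with $H$ acylindrically hyperbolic. Suppose they have a measure equivalence coupling which is integrable from $G$ to $H$. Then the conclusion of Theorem \ref{T:main} holds for $G$. If moreover $G$ is CAT(0) or hierarchically hyperbolic, then $G$ is acylindrically hyperbolic.
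\end{theorem}

\subsection{General setup. Drift}

All three theorems come from a statement about quasi-cocycles with values in $\ell^1(G,E)$, where $E$ is any Banach space. The \emph{drift} of such a quasi-cocycle $q$ is $\lim_n\frac1n\E\|q(w_n)\|$.

\begin{theorem}[Genericity of Morse subgroups]\label{T:generic}
Let $G$ be finitely generated and let $\mu$ be admissible. If some quasi-cocycle $G\to\ell^1(G,E)$ has positive drift, then for every $k\geq1$ the probability that $w_n^{(1)},\dots,w_n^{(k)}$ freely generate a Morse subgroup tends to $1$.
\end{theorem}

In Section \ref{S:drift} we show that a non-zero bounded class forces positive drift. The main step is a local-to-global principle, proved in Section \ref{S:local}, which takes the place of hyperbolicity. It says that if there is little cancellation in $q$ along any three consecutive pieces of a path, then pieces which are further apart cannot cancel at all.

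\subsection{Further questions}
\begin{enumerate}
\item Is every group as in Theorem \ref{T:main} acylindrically hyperbolic?
\item Does Theorem \ref{T:rank} hold for CAT(0) groups with $\ell^2(G)$ in place of $\ell^1(G)$?
\end{enumerate}

\section{Background material}

Throughout, $G$ is finitely generated, $d$ is the word metric for a finite symmetric generating set $S$, and $|g|=d(1,g)$. When a measure $\mu$ is given, we take $S$ to contain its support.

\subsection{Quasi-cocycles}

Let $E$ be a real Banach space and let $V=\ell^1(G,E)$, with the action $(gv)(x)=v(g^{-1}x)$. We pair $V$ with $\ell^\infty(G,E^*)$. By the Hahn--Banach theorem, every $v\in V$ has a \emph{norming functional} $\varphi$, with $\|\varphi\|_\infty\le1$ and $\langle v,\varphi\rangle=\|v\|$.

We use quasi-cocycles in homogeneous form, $c(x,y)=xq(x^{-1}y)$. Thus $c(gx,gy)=gc(x,y)$, and there is a constant $D$ such that
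$$\omega(x,y,z):=\delta c(x,y,z)=c(y,z)-c(x,z)+c(x,y)$$
has norm at most $D$ for all $x,y,z$. The class $[\omega]\in H^2_b(G,V)$ vanishes if and only if $c$ is at bounded distance from a cocycle. The classes obtained in this way form the kernel of the comparison map.

Set $\rho(x,y)=\|c(x,y)\|$. The bound on $\omega$ gives $\rho(x,x)\le D$ and $\|c(x,y)+c(y,x)\|\le2D$. By induction it also gives
\begin{equation}\label{E:chain}
\Big\|c(y_0,y_m)-\sum_{i=0}^{m-1}c(y_i,y_{i+1})\Big\|\le mD\qquad(m\geq1).
\end{equation}
Hence $\rho(x,y)\le L\,d(x,y)$ for $x\ne y$, where $L=D+\max_{s\in S}\rho(1,s)$.

Bounded cohomology with dual coefficients vanishes in positive degrees for amenable groups (see \cite{Mo}). We also use the following two results.

\begin{theorem}[{\cite[Corollary 1.7]{HO}}]\label{T:HO}
If $G$ is acylindrically hyperbolic, then the comparison map $H^2_b(G,\ell^1(G))\to H^2(G,\ell^1(G))$ has infinite-dimensional kernel.
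\end{theorem}

\begin{theorem}[{\cite[Corollary 9]{BM}}]\label{T:BM}
If $G$ is finitely generated, then the inclusion $\ell^1(G)\subset\ell^2(G)$ induces an injection $H^2_b(G,\ell^1(G))\to H^2_b(G,\ell^2(G))$.
\end{theorem}

\subsection{Random walks}

Let $(w_i)_{i\in\Z}$ be the two-sided random walk: $w_0=1$, and the increments $w_i^{-1}w_{i+1}$ are independent with law $\mu$. Since $\rho+D$ satisfies the triangle inequality, Kingman's theorem shows that the drift
$$\ell=\lim_{n\to\infty}\tfrac1n\,\E\rho(1,w_n)$$
exists, and that $\rho(1,w_n)/n\to\ell$ almost surely. If $G$ is non-amenable, the walk is transient by Kesten's theorem.

\subsection{Morse subgroups}

An edge path in the Cayley graph is a \emph{$(\lambda,\kappa)$-quasi-geodesic} if each of its subpaths $p$, with endpoints $p_\pm$, has length at most $\lambda d(p_-,p_+)+\kappa$. A subgroup $H$ is \emph{Morse} if for all $\lambda\geq 1$ and $\kappa\geq 0$ there is $M$ such that every $(\lambda,\kappa)$-quasi-geodesic with endpoints in $H$ lies in the $M$-neighbourhood of $H$. This does not depend on $S$; see \cite{Tr}. An element of infinite order is Morse if it generates a Morse subgroup.

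\section{Positive drift}\label{S:drift}

The idea of this section is to average a bounded cocycle along random walks. It is an elementary form of the Poisson transform used by Burger--Monod \cite{BM} and Kaimanovich \cite{Ka}.

\begin{theorem}\label{T:drift}
Let $c$ be a quasi-cocycle with values in $\ell^1(G,E)$, and let $\mu$ be admissible. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $E=\R$, and $[\omega]\ne0$ in $H^2_b(G,W)$ for $W=\ell^1(G)$;
\item[(b)] $E=L^1(Y)$ for a finite measure space $Y$, the values of $\omega$ are bounded in $W=L^2(G\times Y)$, and $[\omega]\neq0$ in $H^2_b(G,W)$.
\end{enumerate}
Then $\ell>0$.
\end{theorem}

Let $\mu^a$ denote the $a$-th convolution power of $\mu$. Let $A_n,B_n,C_n$ be independent random elements with law $\nu_n=\frac1n(\mu+\mu^2+\dots+\mu^n)$.

\begin{lemma}\label{L:vanish}
If $G$ is non-amenable and $\ell=0$, then for all $x,y,t\in G$ we have $\|c(xA_n,yB_n)(t)\|_E\to0$ in probability.
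\end{lemma}

\begin{proof}
For $v\in E$ put $\theta(v)=\min(\|v\|_E,1)$, and let $u_n=\E\,\theta\big(c(A_n,B_n)(1)\big)$. As $\mu$ is symmetric, $w_{-a}$ and $w_b$ are independent with laws $\mu^a$ and $\mu^b$. By equivariance and stationarity,
$$u_n=\frac1{n^2}\sum_{a,b=1}^n\E\,\theta\big(c(w_{-a},w_b)(1)\big)=\frac1{n^2}\sum_{a,b=1}^n\E\,\theta\big(c(1,w_{a+b})(w_a)\big).$$
Fix $K\ge1$, and call a time $a$ \emph{crowded} if the two-sided walk visits $w_a$ more than $K$ times. The probability $p_K$ of this event does not depend on $a$, and $p_K\to0$ as $K\to\infty$ by transience. Each group element occurs at most $K$ times among the uncrowded times, so
$$\sum_{a=1}^{m-1}\theta\big(c(1,w_m)(w_a)\big)\le K\rho(1,w_m)+\#\{1\le a<m: a\text{ is crowded}\}.$$
Therefore
$$u_n\le \frac1{n^2}\sum_{m=2}^{2n}\big(K\,\E\rho(1,w_m)+mp_K\big).$$
Since $\E\rho(1,w_m)=o(m)$, we get $\limsup u_n\le3p_K$ for every $K$. Thus $u_n\to0$.

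For general $x,y,t$, equivariance lets us assume $t=1$. Choose $j_x,j_y\geq1$ with $\mu^{j_x}(x)>0$ and $\mu^{j_y}(y)>0$, and let $j$ be the larger of the two. We have $\delta_x*\mu^a\le\mu^{a+j_x}/\mu^{j_x}(x)$, and similarly for $y$. So the laws of $xA_n$ and $yB_n$ are at most $C\nu_{n+j}$, with $C$ independent of $n$. Hence $\E\,\theta\big(c(xA_n,yB_n)(1)\big)\le C^2u_{n+j}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:drift}]
In both cases $W$ is a dual module, so $G$ is non-amenable. Suppose that $\ell=0$, and define equivariant cochains
\begin{align*}
\omega_n(x,y,z)&=\E\,\omega(xA_n,yB_n,zC_n),\\
\beta_n(x,y)&=\E\big[\omega(x,xA_n,yB_n)-\omega(x,y,yB_n)\big].
\end{align*}
Their values are bounded in $W$, uniformly in $n$. Expanding $\omega=\delta c$ gives
$$\beta_n(x,y)=\E\,c(xA_n,yB_n)-c(x,y)+\E\,c(x,xA_n)-\E\,c(y,yA_n).$$
The last two terms together form a coboundary, so $\delta\beta_n=\omega_n-\omega$.

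Fix $x,y,z,t\in G$. By Lemma \ref{L:vanish}, $\omega(xA_n,yB_n,zC_n)(t)$ tends to $0$ in probability in $E$. Its norm is at most $D$, so $\omega_n(x,y,z)(t)\to0$ in $E$. It follows that $\omega_n(x,y,z)\to0$ in the weak-$*$ topology of $W$. In case (a), test against finitely supported functions. In case (b), test against bounded functions supported in $T\times Y$ with $T$ finite.

Now let $\beta(x,y)$ be the weak-$*$ limit of $\beta_n(x,y)$ along a non-principal ultrafilter. Then $\beta$ is a bounded equivariant cochain with values in $W$, and $\delta\beta=-\omega$. This contradicts $[\omega]\neq0$.
\end{proof}

\section{A local-to-global principle}\label{S:local}

Fix a quasi-cocycle $c$ with values in $V=\ell^1(G,E)$, and set $\e=1/100$.

\subsection{Efficient chains}

\begin{definition}
A \emph{chain of radius $r$} consists of:
\begin{itemize}
\item a sequence $(y_m)_{m\in\Z}$ in $G$;
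\item vectors $v_m\in V$, with $v_m$ supported in the ball of radius $r$ about $y_m$;
\item a partition of $\Z$ into consecutive non-empty finite intervals $(I_i)_{i\in\Z}$, called \emph{pieces}.
\end{itemize}
We write $x_i=y_{\min I_i}$ and $e_m=\|c(y_m,y_{m+1})-v_m\|+D$. For $\Lambda>0$, the chain is \emph{$\Lambda$-efficient} if for every $i$
\begin{align}
\textstyle\sum_{m\in I_i}\|v_m\|&\le(1+2\e)\Lambda,\tag{E1}\\
\textstyle\sum_{m\in I_i}e_m&\le2\e\Lambda,\tag{E2}\\
\rho(x_{i-1},x_{i+2})&\ge(3-\e)\Lambda.\tag{E3}
\end{align}
\end{definition}

By \eqref{E:chain}, for all $a<b$ we have
\begin{equation}\label{E:approx}
\Big\|c(y_a,y_b)-\sum_{a\le m<b}v_m\Big\|\le\sum_{a\le m<b}e_m .
\end{equation}
Let $\rho_r=\max\{\rho(1,g):|g|\le2r\}$.

\begin{proposition}\label{P:functional}
Consider a $\Lambda$-efficient chain of radius $r$ with $\Lambda>4\rho_r$. There is $\Psi\in\ell^\infty(G,E^*)$, of norm at most $2$ and supported in the $r$-neighbourhood of $\{y_m\}$, such that
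$$\langle c(x_i,x_j),\Psi\rangle\ge(j-i)\Lambda/3\qquad\text{for all }i<j.$$
\end{proposition}

\begin{proof}
Let $T_i$ be the union of the balls of radius $r$ about the points $y_m$ with $m\in I_i$. Let $J_i=I_{i-1}\cup I_i\cup I_{i+1}$.

\emph{Step 1: a functional for each piece.} By (E2), (E3) and \eqref{E:approx}, the vector $\sum_{m\in J_i}v_m$ has norm at least $(3-7\e)\Lambda$. Let $\varphi_i$ be a norming functional for it, and let $\psi_i=\varphi_i1_{T_i}$. By (E1),
$$\sum_{m\in J_i}\sum_{g\in G}\Big(\|v_m(g)\|_E-\langle v_m(g),\varphi_i(g)\rangle\Big)\le(3+6\e)\Lambda-(3-7\e)\Lambda=13\e\Lambda .$$
Every term on the left is non-negative, so the same bound holds for any partial sum. Hence, for every $J\subset J_i$,
\begin{equation}\label{E:any}
\Big\langle\sum_{m\in J}v_m,\psi_i\Big\rangle\ge\sum_{m\in J}\|v_m1_{T_i}\|-13\e\Lambda\ge-13\e\Lambda .
\end{equation}
Applying (E1) to the two neighbouring pieces gives $\sum_{m\in I_i}\|v_m\|\ge(1-11\e)\Lambda$. These vectors are supported in $T_i$, so the first inequality in \eqref{E:any} yields
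\begin{equation}\label{E:full}
\Big\langle\sum_{m\in J}v_m,\psi_i\Big\rangle\ge(1-24\e)\Lambda\qquad\text{whenever }I_i\subset J\subset J_i .
\end{equation}

\emph{Step 2: $T_i\cap T_j=\emptyset$ whenever $j-i\ge2$.} Suppose not, and choose a counterexample with $j-i$ minimal. There are $a\in I_i$ and $b\in I_j$ with $d(y_a,y_b)\le2r$. Put
$$U=\sum_{a\le m<b}v_m,\qquad \Psi'=\sum_{i<t<j}\psi_t .$$
If $i<t<j$ and $i\le s\le j$, then $|s-t|<j-i$. By minimality, $T_s$ and $T_t$ are therefore disjoint unless $|s-t|\le1$.

This has two consequences. First, $\|\Psi'\|_\infty\le2$. Second, only the indices $m\in J_t$ contribute to $\langle U,\psi_t\rangle$, and \eqref{E:full} applies to them. Using \eqref{E:approx}, (E2), and $j-i+1\le3(j-i-1)$, we obtain
\begin{align*}
2\rho_r\ge\langle c(y_a,y_b),\Psi'\rangle&\ge(j-i-1)(1-24\e)\Lambda-4\e(j-i+1)\Lambda\\
&\ge(1-36\e)\Lambda>\Lambda/2 .
\end{align*}
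This contradicts $\Lambda>4\rho_r$.

\emph{Step 3: the global functional.} By Step 2, each point of $G$ lies in at most two of the sets $T_t$. Thus $\Psi=\sum_{t\in\Z}\psi_t$ is well defined and has norm at most $2$.

For $i<j$, let $U$ be the sum of the $v_m$ over $I_i\cup\dots\cup I_{j-1}$. Then $\langle U,\psi_t\rangle$ is at least $(1-24\e)\Lambda$ for $i\le t<j$, by \eqref{E:full}. It is at least $-13\e\Lambda$ for $t=i-1$ and $t=j$, by \eqref{E:any}. It vanishes for all other $t$. With \eqref{E:approx} and (E2), this gives
$$\langle c(x_i,x_j),\Psi\rangle\ge(j-i)(1-28\e)\Lambda-26\e\Lambda\ge(j-i)\Lambda/3 .\qedhere$$
\end{proof}

\subsection{Efficient chains are Morse}

A chain has \emph{mesh} at most $n$ if $d(x_i,x_{i+1})\le n$ and $d(x_i,y_m)\le n$ for all $i$ and all $m\in I_i$. The functional $\Psi$ gives a function on $G$ which grows linearly along the chain and varies slowly far from it. Deducing the Morse property from such a function is a standard argument; compare \cite[Section 3.3]{OTY}.

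\begin{proposition}\label{P:Morse}
Consider a $\Lambda$-efficient chain of radius $r$ and mesh at most $n$, with $\Lambda>\max(4\rho_r,6D)$. Let $\Gamma=\{x_i:i\in\Z\}$. Then the points $x_i$ are distinct. Moreover, every $(\lambda,\kappa)$-quasi-geodesic with endpoints in $\Gamma$ lies in the $M$-neighbourhood of $\Gamma$, where $M$ depends only on $c,r,n,\Lambda,\lambda$ and $\kappa$.
\end{proposition}

\begin{proof}
Let $\Psi$ be as in Proposition \ref{P:functional}. For $i<j$ we have $\rho(x_i,x_j)\ge\Lambda/6>D$, so $x_i\neq x_j$.

Put $F(x)=\langle c(x_0,x),\Psi\rangle$. Then
\begin{equation}\label{E:F}
\big|F(y)-F(x)-\langle c(x,y),\Psi\rangle\big|\le2D .
\end{equation}
Consequently
\begin{equation}\label{E:F2}
|F(y)-F(x)|\le2L\,d(x,y)+2D,\qquad |F(x_j)-F(x_i)|\ge|j-i|\Lambda/3-2D .
\end{equation}

Choose an integer $R\ge6\lambda n(2D+1)/\Lambda$. Next choose an integer $r'$ such that, for every $g$ with $|g|\le R$, the part of $c(1,g)$ outside the ball of radius $r'$ about $1$ has norm at most $1/2$. Let $N$ be an integer greater than $r'+r+n$.

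If $d(x,\Gamma)\ge N$, then $\Psi$ vanishes on the ball of radius $r'$ about $x$. By \eqref{E:F},
\begin{equation}\label{E:slow}
|F(y)-F(x)|\le2D+1\qquad\text{if }d(x,\Gamma)\ge N\text{ and }d(x,y)\le R .
\end{equation}

Now take a $(\lambda,\kappa)$-quasi-geodesic with endpoints in $\Gamma$. Let $p$ be a maximal subpath whose vertices all lie at distance at least $N$ from $\Gamma$. Its endpoints are at distance exactly $N$ from some $x_i$ and $x_j$, so its length $|p|$ satisfies
\begin{equation}\label{E:length}
|p|\le\lambda(2N+n|j-i|)+\kappa .
\end{equation}
Cut $p$ into at most $|p|/R+1$ subpaths of length at most $R$. Then \eqref{E:F2} and \eqref{E:slow} give
$$|j-i|\Lambda/3-4LN-6D\le(2D+1)\big(|p|/R+1\big).$$
Substitute \eqref{E:length} into the right-hand side. By the choice of $R$, the resulting coefficient of $|j-i|$ is at most $\Lambda/6$. Hence $|j-i|$ is bounded in terms of the stated data, and by \eqref{E:length} so is $|p|$. The proposition follows.
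\end{proof}

\section{Genericity of Morse subgroups}

We now build efficient chains from sample paths. As in \cite{TT}, it is enough to control finitely many junctions between the random generators.

\begin{proof}[Proof of Theorem \ref{T:generic}]
Since $\ell>0$, we can fix an integer $b$ with
$$\E\rho(1,w_b)\le(1+\e)\ell b\qquad\text{and}\qquad3D+1\le\e\ell b .$$
For each $u\in G$ with $|u|\le2b$, let $v(u)$ be the restriction of $c(1,u)$ to a finite set, chosen so that $\|v(u)-c(1,u)\|\le1$. Choose $r$ so that all these finite sets lie in the ball of radius $r-2b$ about $1$. Note that $b$ and $r$ do not depend on $n$.

Let $n$ be large and put $\Lambda=\ell n/3$. Divide the first $n$ steps of each of the $k$ walks into three \emph{segments}, whose lengths differ by at most one. Divide each segment into \emph{blocks} of $b$ steps, except that the last block has between $b$ and $2b$ steps.

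Consider a bi-infinite reduced word in the $k$ symbols $w_n^{(1)},\dots,w_n^{(k)}$ and their inverses. Reading it block by block, starting from any point of $G$, gives a sequence $(y_m)$. We take the segments as pieces. To a block which runs from $y$ to $yu$ we assign the vector $yv(u)$ if it is read forwards, and the vector $-yv(u)$ if it is read backwards. This defines a chain of radius $r$ and mesh at most $n$.

We claim that, with probability tending to $1$, all these chains are $\Lambda$-efficient simultaneously.

\emph{Condition (E1).} Apart from the last block, the norms of the vectors in a segment are independent and identically distributed, with mean at most $(1+\e)\ell b$. The last norm is bounded independently of $n$. There are only $3k$ segments, so (E1) follows from the law of large numbers.

\emph{Condition (E2).} We have $e_m\le3D+1\le\e\ell b$ for every block, in either direction. A segment has at most $(n/3+1)/b$ blocks, so (E2) holds for $n\ge3$.

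\emph{Condition (E3).} Three consecutive pieces always come from three different segments. This is clear if they lie in a single letter, or in two letters which belong to different walks. Otherwise, as the word is reduced, they lie in two equal letters, and they are then a cyclic permutation of the three segments of that letter.

Hence $x_{i-1}^{-1}x_{i+2}$ is a product of three independent factors. By the symmetry of $\mu$, it has law $\mu^{n'}$ with $|n'-n|\le2$. At most $(6k)^3$ such products occur. Since $\rho(1,w_n)/n\to\ell$ in probability, they all satisfy (E3) with probability tending to $1$. This proves the claim.

For large $n$ we also have $\Lambda>\max(4\rho_r,6D)$, so Proposition \ref{P:Morse} applies to all these chains, with the same constants. Let $H=\langle w_n^{(1)},\dots,w_n^{(k)}\rangle$. Every finite reduced word extends to a bi-infinite one, and the points $x_i$ of a chain are distinct. So no non-empty reduced word is trivial in $G$, and $H$ is free on the given generators.

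Finally, any two elements of $H$ lie in the set $\Gamma$ of one of these chains, and that set $\Gamma$ lies in the $n$-neighbourhood of $H$. By Proposition \ref{P:Morse}, $H$ is Morse.
\end{proof}

\section{Applications}

\subsection{Unbounded quasi-cocycles}

It remains to deal with quasi-cocycles whose bounded class vanishes. The following lemma is well known, and we include the short proof.

\begin{lemma}\label{L:ends}
If $G$ is finitely generated, non-amenable and one-ended, then every cocycle into $\ell^1(G)$ is bounded.
\end{lemma}

\begin{proof}
Let $c$ be a cocycle in homogeneous form, and put $f(x)=c(1,x)(1)$. Then $c(x,y)(t)=f(t^{-1}y)-f(t^{-1}x)$. In particular, $\sum_x|f(xs)-f(x)|<\infty$ for each $s\in S$.

Let $U_\tau=\{f>\tau\}$, and let $\partial U_\tau$ be its edge boundary. The co-area formula gives $\int_\R|\partial U_\tau|\,d\tau<\infty$. As $G$ is one-ended, for almost every $\tau$ either $U_\tau$ or its complement is finite. By non-amenability, that finite set has at most $C|\partial U_\tau|$ elements, for a fixed constant $C$.

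Let $\tau_0=\inf\{\tau:U_\tau\text{ is finite}\}$. If $\tau_0=\pm\infty$, then $\partial U_\tau\ne\emptyset$ for almost every $\tau$ in a half-line, which is impossible. So $\tau_0\in\R$, and
$$\|f-\tau_0\|_1=\int_{\tau_0}^\infty|U_\tau|\,d\tau+\int_{-\infty}^{\tau_0}|G\setminus U_\tau|\,d\tau\le C\int_\R|\partial U_\tau|\,d\tau<\infty .$$
Therefore $\|c(x,y)\|\le2\|f-\tau_0\|_1$ for all $x,y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorems \ref{T:drift}(a) and \ref{T:generic}, it suffices to find a quasi-cocycle into $\ell^1(G)$ with $[\omega]\ne0$. If the given one has $[\omega]=0$, then it is at bounded distance from an unbounded cocycle. By Lemma \ref{L:ends}, $G$ then has infinitely many ends. By Stallings' theorem it splits over a finite subgroup, so it is acylindrically hyperbolic \cite{Os2}. Theorem \ref{T:HO} now supplies the required quasi-cocycle.
\end{proof}

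\subsection{CAT(0) groups and hierarchically hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{T:rank}]
The implication (1)$\Rightarrow$(2) is Theorem \ref{T:HO}. If (2) holds, then $G$ is non-amenable, and a quasi-cocycle with $[\omega]\neq 0$ is unbounded. This gives (3).

If (3) holds, then Theorem \ref{T:main} with $k=1$ gives a Morse element $g$. In a hierarchically hyperbolic group, every Morse element is loxodromic for an acylindrical action on a hyperbolic space \cite{ABD}, and (1) follows.

In the CAT(0) case $g$ has an axis, and this axis is Morse by the \v Svarc--Milnor lemma. The boundary line of a flat half-plane is not Morse, so $g$ has rank one. Lastly, if $G$ contains a rank one isometry and is not virtually cyclic, then it is acylindrically hyperbolic \cite{Si2,Os2}.
\end{proof}

\subsection{Measure equivalence}\label{S:ME}

A \emph{coupling} of $G$ and $H$ is a standard measure space $(\Omega,m)$ with commuting, free, measure preserving actions of the two groups, which have fundamental domains $Y$ (for $G$) and $X$ (for $H$) of finite positive measure. Define $\chi\colon\Omega\to H$ by the condition $u\in\chi(u)X$. The coupling is \emph{integrable from $G$ to $H$} if $X$ can be chosen so that $\int_X|\chi(gx)|\,dm(x)<\infty$ for every $g\in G$.

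For an $H$-equivariant cochain $\alpha\colon H^{j+1}\to\ell^p(H)$, the \emph{induced cochain} is
$$\tilde\alpha(g_0,\dots,g_j)(u)=\alpha\big(\chi(g_0^{-1}u),\dots,\chi(g_j^{-1}u)\big)(1).$$
It is $G$-equivariant, and induction commutes with $\delta$. Splitting $\Omega$ into the translates $hX$ gives
\begin{equation}\label{E:induce}
\|\tilde\alpha(g_0,\dots,g_j)\|_{L^p(\Omega)}^p=\int_X\big\|\alpha\big(\chi(g_0^{-1}x),\dots,\chi(g_j^{-1}x)\big)\big\|_p^p\,dm(x).
\end{equation}
The representation of $G$ induced from $\ell^2(H)$ is $L^2(\Omega)$. By Monod and Shalom \cite[Theorem 4.4]{MSh}, induction gives an injection
$$H^2_b(H,\ell^2(H))\to H^2_b(G,L^2(\Omega)).$$

\begin{proof}[Proof of Theorem \ref{T:ME}]
By Theorems \ref{T:HO} and \ref{T:BM}, $H$ has a quasi-cocycle $c$ into $\ell^1(H)$ such that $\omega=\delta c$ is non-zero in $H^2_b(H,\ell^2(H))$. We have $\|c(1,h)\|_1\le L|h|+D$. So by \eqref{E:induce} and integrability, $\tilde c$ takes values in $L^1(\Omega)=\ell^1(G,L^1(Y))$.

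Again by \eqref{E:induce}, $\delta\tilde c=\tilde\omega$ is bounded both in $L^1(\Omega)$ and in $L^2(\Omega)$. Its class in $H^2_b(G,L^2(\Omega))$ is non-zero, by the theorem of Monod and Shalom. Theorem \ref{T:drift}(b) shows that $\tilde c$ has positive drift, and Theorem \ref{T:generic} applies.

In particular, $G$ contains a Morse element and is not virtually cyclic. The last assertion now follows as in the proof of Theorem \ref{T:rank}.
\end{proof}

\begin{thebibliography}{MMS}
\bibitem[ABD]{ABD} C. Abbott, J. Behrstock and M. Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B 8 (2021).
\bibitem[AZ]{AZ} C. Abbott and S. Zbinden, \emph{A non-loxodromic Morse element in a Morse local-to-global group}, preprint (2025).
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Bounded cohomology with coefficients in uniformly convex Banach spaces}, Comment. Math. Helv. 91 (2016).
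\bibitem[BF]{BF} M. Bestvina and K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009).
\bibitem[BM]{BM} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. 12 (2002).
\bibitem[CF]{CF} P.-E. Caprace and K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. 19 (2010).
\bibitem[CS]{CS} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).
\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem[DMS]{DMS} C. Dru\c tu, S. Mozes and M. Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. 362 (2010).
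\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Bounded cohomology and isometry groups of hyperbolic spaces}, J. Eur. Math. Soc. 10 (2008).
\bibitem[HO]{HO} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).
\bibitem[Ka]{Ka} V. Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. 13 (2003).
\bibitem[MS]{MS} J. Maher and A. Sisto, \emph{Random subgroups of acylindrically hyperbolic groups and random covering results}, Int. Math. Res. Not. (2019).
\bibitem[MMS]{MMS} I. Mineyev, N. Monod and Y. Shalom, \emph{Ideal bicombings for hyperbolic groups and applications}, Topology 43 (2004).
\bibitem[Mo]{Mo} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the ICM, Madrid (2006).
\bibitem[MSh]{MSh} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006).
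\bibitem[Os1]{Os1} D. Osin, \emph{$L^2$-Betti numbers and non-unitarizable groups without free subgroups}, Int. Math. Res. Not. (2009).
\bibitem[Os2]{Os2} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[OTY]{OTY} D. Osin, K. Toyosawa and Z. Yang, \emph{A paradoxical route from hyperbolic geometry to proper proximality}, arXiv:2609.21896.
\bibitem[Si1]{Si1} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).
\bibitem[Si2]{Si2} A. Sisto, \emph{Contracting elements and random walks}, J. Reine Angew. Math. 742 (2018).
\bibitem[St]{St} J. Stallings, \emph{Group theory and three-dimensional manifolds}, Yale University Press (1971).
\bibitem[TT]{TT} S. Taylor and G. Tiozzo, \emph{Random extensions of free groups and surface groups are hyperbolic}, Int. Math. Res. Not. (2016).
\bibitem[Th]{Th} A. Thom, \emph{Low degree bounded cohomology and $L^2$-invariants for negatively curved groups}, Groups Geom. Dyn. 3 (2009).
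\bibitem[Tr]{Tr} H. C. Tran, \emph{On strongly quasiconvex subgroups}, Geom. Topol. 23 (2019).
\end{thebibliography}

\end{document}
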